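\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem*}{Main Theorem}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\K}{\mathbb K}
\newcommand{\kk}{\Bbbk}
\newcommand{\g}{\mathfrak g}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\bB}{\mathbf B}
\newcommand{\bi}{\mathbf i}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\vpi}{\varpi}
\newcommand{\De}{\Delta}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}

\begin{document}
\title[The integral Berenstein--Zelevinsky conjecture]
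{The integral Berenstein--Zelevinsky conjecture\\ for Kac--Moody groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the quantized coordinate rings of the double Bruhat cells of all symmetrizable Kac--Moody groups are quantum cluster algebras over $\Z[q^{\pm1/2}]$, with the Berenstein--Zelevinsky seed of an arbitrary double reduced word as initial seed. They equal the corresponding upper quantum cluster algebras, and all cluster monomials belong to the localized dual canonical basis up to powers of $q^{1/2}$. The equalities of algebras persist over every integral domain, also at roots of unity. For every simply connected simple algebraic group we further prove that the integral quantized coordinate ring of the group itself is generated by its quantum cluster variables. This settles the cases $G_2$, $F_4$ and $E_8$ left open by Oya, Qin and Yakimov.
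\end{abstract}
\maketitle

\section{Introduction}

Fomin and Zelevinsky \cite{FZ} designed cluster algebras as a tool for describing dual canonical bases. To apply this tool to a quantized coordinate ring one needs two theorems: that the integral form of the ring is a quantum cluster algebra, and that the cluster monomials are elements of the basis. For quantum unipotent cells both are known for all symmetrizable Kac--Moody algebras \cite{GLS,GY3,KKKO,M,Q1}.

The next family consists of the double Bruhat cells
$$
G^{u,w}=B^+uB^+\cap B^-wB^-,\qquad u,w\in W.
$$
Their coordinate rings are upper cluster algebras, by Berenstein--Fomin--Zelevinsky \cite{BFZ} in finite type and by Williams \cite{W} in Kac--Moody type. Shen and Weng \cite{SW} showed that the structure does not depend on the choice of a double reduced word. Berenstein and Zelevinsky \cite{BZ} attached quantum seed data to double words for all symmetrizable Cartan matrices. In finite type they conjectured that these data describe the quantized coordinate rings $R_q[G^{u,w}]$. Goodearl and Yakimov \cite{GY2} proved the conjecture for unshuffled words, over infinite fields and for $q$ not a root of unity.

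The subsequent work on these rings has concerned finite type. Qin and Yakimov \cite{QY} treated all double words. They also showed that $R_q[G]$ is an upper quantum cluster algebra with noninverted frozen variables over $\K:=\mathbb Q(q^{1/2})$. Oya, Qin and Yakimov \cite{OQY} proved the latter over $\A:=\Z[q^{\pm1/2}]$. Building on \cite{O}, they showed that $R_q[G]$ is generated by cluster variables over $\A$ in types $A$--$D$, $E_6$, $E_7$, over $\A[(q^2+1)^{-1}]$ in type $G_2$, and over $\K$ in type $E_8$. Type $F_4$ was done over $\K$ by Dey \cite{D}, and classically over $\C$ by Desmet and Dey \cite{DD}. Fei and Liu \cite{FL} identified Kashiwara's basis of $R_q[G]$ with the common triangular basis, which contains the cluster monomials.

In this paper we remove the restrictions on the type and on the base ring. Denote by $\cA(\Sigma)$ and $\cU(\Sigma)$ the quantum cluster algebra and the upper quantum cluster algebra of a seed $\Sigma$ over $\A$, with the frozen variables inverted. Denote by $\ol\cA(\Sigma)$ and $\ol\cU(\Sigma)$ the versions in which they are not inverted.

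\begin{maintheorem*}
Let $\g$ be a symmetrizable Kac--Moody algebra, let $u,w\in W$, and let $\Sigma_\bi$ be the Berenstein--Zelevinsky seed of any double reduced word $\bi$ for $(u,w)$.

{\rm(1)} We have
$$
R_q[G^{u,w}]_\A=\cA(\Sigma_\bi)=\cU(\Sigma_\bi),
$$
and the seeds $\Sigma_\bi$ for different $\bi$ are mutation equivalent. For every integral domain $\kk$ and every choice of $q^{1/2}\in\kk^*$, the algebra $R_q[G^{u,w}]_\A\otimes_\A\kk$ equals the quantum cluster algebra and the upper quantum cluster algebra of $\Sigma_\bi$ over $\kk$.

{\rm(2)} Kashiwara's dual canonical basis induces an $\A$-basis of $R_q[G^{u,w}]_\A$. It contains all quantum cluster monomials up to powers of $q^{1/2}$.

{\rm(3)} If $G$ is a connected, simply connected, simple algebraic group of any type and $u=w=w_0$, then
$$
R_q[G]_\A=\ol\cA(\Sigma_\bi).
$$
\end{maintheorem*}

Part (1) extends the theorem of \cite{GY2} to Kac--Moody type, to integral forms, and to roots of unity. The abstract cluster algebras of the seeds in question, and their triangular bases, were studied by Qin \cite{Q2}. The point of (1) and (2) is their identification with the quantized coordinate rings and with Kashiwara's basis. Part (3) is new in types $G_2$, $F_4$ and $E_8$. One of its two inclusions is taken from \cite{OQY}, and we prove the other by an argument that is uniform in the type.

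The proof has two steps.

(I) We attach a new vertex $i'$ to each vertex $i$ of the Dynkin diagram. We then show that $R_q[G^{u,w}]$ agrees, up to central variables and a torus factor, with the quantum unipotent cell of
$$
u\cdot\prod_i s_{i'}\cdot w^{-1}
$$
in the larger Kac--Moody algebra. The identification sends quantum minors to quantum minors and dual canonical basis to dual canonical basis. Thus (1) and (2) reduce to theorems on unipotent cells. No twist map is needed, nor are the lowest weight matrix coefficients on which \cite{GY2} relies.

(II) For (3) we show that the cluster variables generate the coordinate ring of every Weyl translate of the big cell in the quantum flag variety. By standard monomial theory they then generate the multihomogeneous coordinate ring in all large degrees. The antipode identity brings us down from large degrees to the whole of $R_q[G]_\A$.

Enlarging the Dynkin diagram is an established technique. It was used by Li \cite{Li} and Fang--He \cite{FH} for canonical bases of tensor products, and by Bao--He \cite{BH} for total positivity. Qin \cite{Q2} and Bi \cite{Bi} used it for the cluster algebras of positive braids. The last paper, which deduces a cluster structure on bosonic extensions from \cite{GY3}, is closest to step (I). Our comparison of seeds that differ in their frozen variables is an instance of Qin's correction technique, see \cite{Q2}. The passage from a pair of words to a single word is in the spirit of the reflection maps of \cite{SW}.

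Sect.~\ref{back} contains the definitions and the results that we quote. Sect.~\ref{frame} constructs the isomorphism of step (I), and Sect.~\ref{clust} deduces (1) and (2). Sect.~\ref{group} carries out step (II). Algebras of functions are taken over $\A$ unless stated otherwise. We write $f\doteq f'$ if $f\in q^{\Z/2}f'$, and $q^*$ stands for an unspecified element of $q^{\Z/2}$.

\section{Quantum groups and quantum seeds}\label{back}

In this section we fix conventions, define the quantum double Bruhat cells and their seeds, and state the facts on quantum unipotent cells that will be used.

\subsection{Quantum cluster algebras}
A quantum seed $\Sigma$ \cite{BZ} consists of a quantum torus $T(\Sigma)$ and vectors $b_k\in\Z^n$ indexed by the exchangeable indices $k$. The torus has an $\A$-basis $X^g$, $g\in\Z^n$, with $X^gX^h=q^{\Lambda(g,h)/2}X^{g+h}$ for a skew-symmetric form $\Lambda$. One requires that $\Lambda(b_k,e_l)=0$ for $l\ne k$, and that the numbers $\Lambda(b_k,e_k)$ be nonzero and of the same sign. Mutation at $k$ replaces $X_k=X^{e_k}$ by
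\begin{equation}\label{mut}
X'_k=X^{-e_k+[b_k]_+}+X^{-e_k+[-b_k]_+}
\end{equation}
and mutates the matrix with columns $b_k$. The algebra $\cA(\Sigma)$ is generated by the variables of all seeds mutation equivalent to $\Sigma$ and the inverses of the frozen ones. The algebra $\cU(\Sigma)$ is the intersection of the tori of these seeds. Negating all $b_k$ changes neither algebra. The same definitions apply over an integral domain $\kk$ with $q^{1/2}\in\kk^*$, which we indicate by a subscript.

An anti-involution that inverts $q^{1/2}$ and fixes the variables of one seed fixes the monomials $X^g$ of all seeds \cite[\S6]{BZ}.

\subsection{Quantized coordinate rings}\label{qcr}
Let $(c_{ij})_{i,j\in J}$ be an invertible generalized Cartan matrix with $d_ic_{ij}=d_jc_{ji}$, and let $I\subseteq J$. Let $\g$ be the Kac--Moody algebra of $(c_{ij})_{i,j\in I}$, with Weyl group $W$, root lattice $Q$, and weight lattice
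$$
P=\bigoplus_{j\in J}\Z\vpi_j,\qquad \al_i=\sum_{j\in J}c_{ji}\vpi_j .
$$
As in \cite{W}, the indices in $J\setminus I$ serve to realize singular Cartan matrices. Every symmetrizable Cartan matrix occurs in this way (see \S\ref{stat}), and for an invertible one we can take $I=J$. We have $\langle h_j,\vpi_k\rangle=\delta_{jk}$ and $(\al_j,\vpi_k)=d_j\delta_{jk}$. Let $P^+$ be the set of weights that are dominant with respect to $I$.

Let $U$ be the quantized enveloping algebra over $\K$, generated by $E_i,F_i$ $(i\in I)$ and $U^0=\K[\mathrm{Hom}(P,\Z)]$. Its coproduct is given by $E_i\mapsto E_i\otimes1+K_i\otimes E_i$ and $F_i\mapsto F_i\otimes K_i^{-1}+1\otimes F_i$, as in \cite{L1}. For $\la\in P^+$ let $V(\la)$ be the integrable module with highest weight vector $v_\la$.

The matrix coefficients $c_{\xi,m}(a)=\xi(am)$, with $m\in V(\la)$ and $\xi$ in the restricted dual, span an algebra. Let $\cO=R_q[G]_\A$ consist of its elements that take values in $\A$ on Lusztig's integral form $\dot U_\A$. If $m\in V(\la)_\nu$ and $\xi\in(V(\la)_\mu)^*$, then $c_{\xi,m}$ has \emph{biweight} $(\mu,\nu)$. The algebra $U$ acts on matrix coefficients by $a\cdot c_{\xi,m}=c_{\xi,am}$.

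The extremal vectors $v_{x\la}$, $x\in W$, are obtained from $v_\la$ by applying divided powers of the $F_i$. Let $\xi_{x\la}$ be the dual functionals. The quantum minors are $\De_{x\la,y\la}:=c_{\xi_{x\la},v_{y\la}}$. If $\ell(xx')=\ell(x)+\ell(x')$ and $\ell(yy')=\ell(y)+\ell(y')$, then
\begin{equation}\label{comm}
\De_{xx'\mu,y\mu}\,\De_{x\la,yy'\la}
=q^{(x'\mu,\la)-(\mu,y'\la)}\De_{x\la,yy'\la}\,\De_{xx'\mu,y\mu},
\end{equation}
see \cite[\S10]{BZ} and \cite[\S9.1]{KKKO}.

Let $\cN$ be the graded dual of $U^+_\A$, with the product dual to Lusztig's twisted coproduct \cite[\S1.2]{L1}. Its dual canonical basis will be denoted by $\bB(\cN)$. If $f,f'\in\cO$ have biweights $(\mu,\nu)$ and $(\mu',\nu')$, their restrictions to $U^+$ have degrees $\mu-\nu$ and $\mu'-\nu'$, and
\begin{equation}\label{res}
(ff')|_{U^+}=q^{(\nu,\mu'-\nu')}f|_{U^+}\cdot f'|_{U^+}.
\end{equation}
Set $D(x\la,y\la):=\De_{x\la,y\la}|_{U^+}$. For $g\in\cN_\be$ set $g^\flat(a):=q^{(\be,\be)/2}\,\ol{g(\ol a)}$. By \cite[1.2.11]{L1}, $\flat$ is an anti-involution of $\cN$. It fixes the \emph{normalized minors} $q^{(\be,\be)/4}D(x\la,y\la)$, where $\be=x\la-y\la$.

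Kashiwara's dual canonical basis $\bB$ of $\cO$ consists of homogeneous elements and has the following properties, see \cite{Ka1,Ka3} and \cite[\S8]{KKKO}.

\smallskip
(B1) Consider the matrix coefficients of the upper global bases of the modules $V(\la)$ and of their duals. Let $\mathcal L$ be their span over the ring of rational functions in $q$ that are regular at $0$. Then $\bB$ consists of the bar-invariant elements of $\cO\cap\mathcal L$ that are congruent modulo $q\mathcal L$ to one of these matrix coefficients.

(B2) If $b\in\bB$ has biweight $(\mu,\nu)$ and $E_ib=0$, then $F_i^{(\langle h_i,\nu\rangle)}b\in\bB$.

(B3) For $b\in\bB$ we have $b|_{U^+}\in\bB(\cN)\cup\{0\}$. Distinct elements of the same biweight have distinct restrictions unless both restrictions vanish.

\subsection{Double Bruhat cells and their seeds}\label{seeds}
For a reduced expression $x=s_{j_1}\cdots s_{j_n}$ set
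$$
U_x^+:=\K[E_{j_1}]\cdots\K[E_{j_n}],\qquad U_x^-:=\K[F_{j_1}]\cdots\K[F_{j_n}].
$$
These spaces depend only on $x$ \cite{Ka2}. The commutation relations of $U$ give
\begin{equation}\label{EF}
\K[E_j]\K[F_k]M=\K[F_k]\K[E_j]M
\end{equation}
for every $U^0$-stable subspace $M$ of a weight module.

Following \cite[\S9]{BZ}, let $\cI_{u,w}\subset\cO$ be the ideal of functions that vanish on $U^+_wU^-_uU^0$, and set
$$
R^{u,w}=R_q[G^{u,w}]_\A:=(\cO/\cI_{u,w})\big[\De_{u\vpi_j,\vpi_j}^{-1},\ \De_{\vpi_j,w^{-1}\vpi_j}^{-1},\ j\in J\big].
$$
We call the inverted elements the \emph{frozen minors}. It will be shown along the way that they are regular and normal in $\cO/\cI_{u,w}$. Let $\bB^{u,w}$ be the set of products of a Laurent monomial in the frozen minors with a nonzero image of an element of $\bB$. The first assertion in part (2) of the Main Theorem means that representatives of the $\doteq$-classes in $\bB^{u,w}$ form an $\A$-basis.

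A double reduced word $\bi=(i_1,\dots,i_L)$ is a shuffle of a reduced word for $u$, written with negative letters, and a reduced word for $w$, written with positive letters. Let $\ep_k$ be the sign of $i_k$. Set $(x_0,y_0):=(1,w^{-1})$ and
$$
(x_k,y_k):=
\begin{cases}
(x_{k-1}s_{|i_k|},\,y_{k-1}),&\ep_k=-1,\\
(x_{k-1},\,y_{k-1}s_{|i_k|}),&\ep_k=+1,
\end{cases}
$$
so that $(x_L,y_L)=(u,1)$. The seed $\Sigma_\bi$ is indexed by $J\sqcup[1,L]$, and its variables are
$$
X_j:=\De_{\vpi_j,w^{-1}\vpi_j}\quad(j\in J),\qquad
X_k:=\De_{x_k\vpi_{|i_k|},\,y_k\vpi_{|i_k|}}\quad(k\in[1,L]).
$$
They quasicommute by \eqref{comm}, which defines $\Lambda$. We regard $j\in J$ as a position with letter $j$ that precedes the word. Let $k^-$ and $k^+$ be the previous and the next position with the same letter as $k$, up to sign. The exchangeable indices are the $k\in[1,L]$ for which $k^+$ exists.

Each minor $\De_{x_k\vpi_j,y_k\vpi_j}$, $j\in J$, is a variable of $\Sigma_\bi$. We call these the variables of \emph{stage} $k$. Let $e^{(k)}:P\to\Z^{J\sqcup[1,L]}$ be the linear map that sends $\vpi_j$ to the basis vector of this variable. For an exchangeable $k$ set $i=|i_k|$ and $a_l=e^{(l)}(\al_i)$, and define $b_k$ by
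\begin{equation}\label{bk}
2b_k=\ep_{k^+}a_{k^+}-\ep_ka_{k-1}+\sum_{k<l<k^+}\ep_l(a_l-a_{l-1}).
\end{equation}
Since $a_l-a_{l-1}=c_{|i_l|,i}(e_l-e_{l^-})$, reading off coefficients gives the exchange matrix \cite[Eq.~(8.7)]{BZ}. The next lemma is essentially \cite[Theorem 8.3]{BZ}.

\begin{lemma}\label{compat}
The monomial $X^{b_k}$ has biweight $(0,0)$, and $\Lambda(b_k,e_l)=2d_{|i_k|}\delta_{kl}$.
\end{lemma}

\begin{proof}
Let $k\le s<k^+$. Write $2b_k=b'+b''$, where $b''$ consists of $\ep_{k^+}a_{k^+}$ and the summands with $l>s$. The vector $a_l$ has biweight $(x_l\al_i,y_l\al_i)$. The sums telescope, so $b''$ has biweight $(x_s\al_i,-y_s\al_i)$ and $b'$ has the opposite one. This proves the first claim.

Let $h$ correspond to a variable of stage $s$, of biweight $(\mu',\nu')$, and let $g$ have biweight $(\mu,\nu)$. By \eqref{comm}, $\Lambda(g,h)=(\mu,\mu')-(\nu,\nu')$ if $g$ involves only stages $\ge s$. The formula holds with the opposite sign if $g$ involves only stages $\le s$. Hence $\Lambda(b_k,e^{(s)}(\vpi_j))$ equals $2(\al_i,\vpi_j)$ for $k\le s<k^+$, and it vanishes for all other $s$.
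\end{proof}

\subsection{Quantum unipotent cells}\label{unip}
Let $z=s_{j_1}\cdots s_{j_n}$ be a reduced expression and $z_k=s_{j_1}\cdots s_{j_k}$. Let $D^j_{[a,b]}$ be the normalization of $D(z_{a-1}\vpi_j,z_b\vpi_j)$, and set $\theta_k:=D^{j_k}_{[k,k]}$. The ordered monomials in $\theta_1,\dots,\theta_n$ form a basis of a subalgebra $\cN(z)\subseteq\cN$, which is spanned by a subset of $\bB(\cN)$ \cite{Ki}.

A \emph{chain} is an increasing sequence of intervals in $[1,n]$, of cardinalities $1,\dots,n$. Its $m$-th variable $D_m$ is $D^j_{[a,b]}$, where $[a,b]$ is the $m$-th interval and $j$ is the letter of the position added at step $m$. The index $m$ is exchangeable if the same letter is added again later.

\begin{theorem}\label{known}
{\rm(a)} \cite[Theorem 7.3]{GY3}, \cite[Theorem 8.2]{GY1}. The variables of each chain belong to a quantum seed. Its exchange vectors are the unique solutions $\wt b_m$ of
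$$
\deg D^{\wt b_m}=0,\qquad \Lambda(\wt b_m,e_l)=2\varepsilon d_j\delta_{ml},
$$
where $j$ is the letter of step $m$ and $\varepsilon$ is a fixed sign. These seeds are mutation equivalent, and $\cN(z)=\ol\cA=\ol\cU$. In particular each $\theta_k$ is a cluster variable.

For the chain $([1,m])_m$, the only nonzero entry of row $n$ of the exchange matrix is $\pm1$, in the column of the previous occurrence of $j_n$. The row is zero if there is no previous occurrence. The other columns form the exchange matrix for $z_{n-1}$.

{\rm(b)} \cite{GY1,GY3}. Suppose that position $k$ is added at step $m$, and that $m'$ is the last earlier step with the same letter. Then
$$
\theta_k=q^*D_{m'}^{-1}D_m+(\text{a Laurent polynomial in }D_1,\dots,D_{m-1}),
$$
where $D_{m'}:=1$ if there is no such step.

{\rm(c)} \cite{Ki}, \cite[Theorem 4.13]{KO}. The frozen variables quasicommute with all homogeneous elements of $\cN(z)$, and multiplication by them preserves $\bB(\cN)\cap\cN(z)$ up to $\doteq$. So the localization $\cC(z)$ of $\cN(z)$ at them has a localized dual canonical basis $\bB(z)$. The identity of $\cN(z)$ extends to a graded homomorphism $\psi:\cN\to\cC(z)$ with kernel $(U^+_{z^{-1}})^\perp$. It sends the elements of $\bB(\cN)$ outside the kernel to distinct elements of $\bB(z)$, up to $\doteq$.

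{\rm(d)} \cite[Theorem 9.5.1]{Q1}, see also \cite{KKKO,M}. All cluster monomials belong to $\bB(z)$ up to $\doteq$.
\end{theorem}

Part (b) is the recursion for the prime elements of a quantum nilpotent algebra, solved for the last generator. By (c), the anti-involution $\flat$ extends to $\cC(z)$ and commutes with $\psi$.

\section{Double Bruhat cells as unipotent cells}\label{frame}

In this section we carry out step (I). We construct a homomorphism from $\cO$ to a quantum unipotent cell of a larger Kac--Moody algebra, and determine its kernel and its image.

\subsection{Statement of the result}\label{stat}
Let $C=(c_{ij})_{i,j\in I}$ be any symmetrizable Cartan matrix. Set $\wt I:=I\sqcup\{i'\mid i\in I\}$, $d_{i'}:=d_i$, and
$$
\wt C:=\begin{pmatrix}C&-1\\-1&2\end{pmatrix},
$$
where the scalars denote scalar matrices. The number $\det\wt C=\det(2C-1)$ is odd. So the pair $I\subset\wt I$ is a datum as in \S\ref{qcr}, which we call the \emph{framed datum}. Its algebras will be denoted by $\wh\cO$ and $\wh R^{u,w}$, and its weight lattice by $\wt P$. The objects attached to the Kac--Moody algebra of $\wt C$ itself carry a tilde. For $u,w\in W$ set
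$$
s:=\prod_{i\in I}s_{i'},\qquad p:=us,\qquad z:=pw^{-1}.
$$
The roots $u\al_{i'}$ and $p\al_i=u(\al_i+\al_{i'})$ are positive. Hence $p$ is the shortest element of $pW$, and $\ell(z)=\ell(u)+|I|+\ell(w)$.

For a $\wt Q$-graded algebra $Z$ define
$$
Z^\natural:=\bigoplus Z_\be[\nu],\qquad
(g[\nu])(g'[\nu']):=q^{(p\nu,\deg g')}gg'[\nu+\nu'].
$$
The sum is over the pairs $(\be,\nu)\in\wt Q\times\wt P$ such that
\begin{equation}\label{cons}
\text{the coefficient of $\al_{i'}$ in $\be$ equals $\langle h_{i'},\nu\rangle$ for all $i\in I$.}
\end{equation}
Thus $\be$ determines $\nu$ up to $\bigoplus_{i\in I}\Z\vpi_i$.

\begin{theorem}\label{iso}
The frozen minors are regular normal elements of $\wh\cO/\cI_{u,w}$, and there is an algebra isomorphism $\Psi:\wh R^{u,w}\to\cC(z)^\natural$ with the following properties.

{\rm(a)} $\Psi(\De_{x\la,y\la})=\psi(D(x\la,py\la))[y\la]$ for all $x,y\in W$ and all $\wt I$-dominant $\la$.

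{\rm(b)} Up to $\doteq$, it maps $\bB^{u,w}$ onto the basis $\{g[\nu]\mid g\in\bB(z)\}$ of $\cC(z)^\natural$.
\end{theorem}

\subsection{Levi subalgebras}\label{levi}
Let $I\subseteq J$ be any datum. Let $\cO_I$ and $\cO_J$ be the algebras attached to $I\subseteq J$ and to $J\subseteq J$. The minors $t_j:=\De_{\vpi_j,\vpi_j}$, $j\in J\setminus I$, are central units of $\cO_I$, and multiplication by them permutes $\bB_I$.

Let $\cO_I^+\subseteq\cO_I$ consist of the sums of matrix coefficients of the modules $V_I(\la)$ with $J$-dominant $\la$. It is a subalgebra, and $\cO_I=\cO_I^+[t_j^{-1}]$. For such $\la$, the module $V_I(\la)$ is the sum of the weight spaces of $V_J(\la)$ with weights in $\la+Q_I$. We call it the \emph{top} of $V_J(\la)$. Extending functionals by zero from the top defines a map $\iota$ from $\cO_I^+$ to matrix coefficients of $U_J$, with $\iota(f)|_{U_I}=f$.

\begin{lemma}\label{iota}
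The map $\iota$ is an injective algebra homomorphism $\cO_I^+\to\cO_J$, and $\iota(\bB_I\cap\cO_I^+)\subseteq\bB_J$.
\end{lemma}

\begin{proof}
Consider the sum of the weight spaces of $V_J(\la)\otimes V_J(\mu)$ with weights in $\la+\mu+Q_I$. It equals $V_I(\la)\otimes V_I(\mu)$. It is also the sum of the tops of those irreducible summands whose highest weights lie in $\la+\mu+Q_I$. Hence $\iota$ is multiplicative.

For homogeneous $a^\pm\in U_J^\pm$, the function $\iota(f)$ vanishes on $a^-U^0a^+$ unless both $a^\pm$ belong to $U_I$. So $\iota$ preserves integrality. It commutes with the bar involution. The upper global basis of $V_I(\la)$ is the part of that of $V_J(\la)$ lying in the top, and the same holds for the duals. The last claim now follows from (B1).
\end{proof}

\subsection{Construction of $\Psi$}
We apply \S\ref{levi} to the framed datum and write $t_i$ for $t_{i'}$. Fix a reduced expression $p=s_{k_1}\cdots s_{k_r}$ and set $p_a:=s_{k_{a+1}}\cdots s_{k_r}$. For a vector $m$ of weight $\nu$ in the top of $\wt V(\la)$ define
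$$
m_r:=m,\qquad m_{a-1}:=F_{k_a}^{(\langle h_{k_a},p_a\nu\rangle)}m_a,\qquad T_pm:=m_0 .
$$
We claim that
\begin{equation}\label{high}
E_{k_a}m_a=0\quad\text{for all }a.
\end{equation}
Indeed, $\gamma=p_a^{-1}\al_{k_a}$ is a positive root with $p\gamma<0$, so $\gamma\notin Q$. Hence $\nu+\gamma$ is not a weight of $\wt V(\la)$, and neither is $p_a\nu+\al_{k_a}=p_a(\nu+\gamma)$. In particular $T_p$ is injective, and $T_pv_{y\la}=v_{py\la}$ for $y\in W$.

We let $T_p$ act on $\iota(\wh\cO^+)$ by $T_pc_{\xi,m}=c_{\xi,T_pm}$, and define
$$
\Phi:\wh\cO^+\to\wt\cN,\qquad \Phi(f):=(T_p\iota(f))|_{\wt U^+}.
$$
Suppose that $f$ and $f'$ are killed by $E_k$ and have $h_k$-weights $n$ and $n'$. The coproduct formula \cite[3.1.5]{L1} gives $F_k^{(n+n')}(ff')=(F_k^{(n)}f)(F_k^{(n')}f')$. By \eqref{high}, $T_p$ is therefore multiplicative.

If $f$ has biweight $(\mu,\nu)$, then $\Phi(f)$ has degree $\mu-p\nu$, and the pair $(\mu-p\nu,\nu)$ satisfies \eqref{cons}. By \eqref{res}, the formula
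$$
\Psi(f):=\psi(\Phi(f))[\nu]
$$
defines an algebra homomorphism $\wh\cO^+\to\cC(z)^\natural$. It sends different biweights to different components, and it satisfies Theorem \ref{iso}(a). With $\tau_i:=D(\vpi_{i'},z\vpi_{i'})$, we get for $i\in I$
\begin{equation}\label{frozen}
\begin{gathered}
\Psi(t_i)=\tau_i[\vpi_{i'}],\qquad \Psi(\De_{u\vpi_i,\vpi_i})=1[\vpi_i],\\
\Psi(\De_{\vpi_i,w^{-1}\vpi_i})=D(\vpi_i,z\vpi_i)[w^{-1}\vpi_i].
\end{gathered}
\end{equation}
These are units of $\cC(z)^\natural$ that quasicommute with all homogeneous elements. In particular $\Psi$ extends to $\wh\cO$. Lemma \ref{iota}, (B2), \eqref{high} and (B3) give
\begin{equation}\label{based}
\Phi(\bB\cap\wh\cO^+)\subseteq\bB(\wt\cN)\cup\{0\}.
\end{equation}

\subsection{The kernel and the image}

\begin{lemma}\label{ker}
The kernel of $\Psi:\wh\cO\to\cC(z)^\natural$ is $\cI_{u,w}$.
\end{lemma}

\begin{proof}
It suffices to consider a homogeneous $f\in\wh\cO^+$. Put $m=\iota(f)$, and define the elements $m_a$ of the module of matrix coefficients as above. We show by descending induction on $a$ that
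$$
U^+_{p_a^{-1}}m_a=U^-_{p_a}m .
$$
This is trivial for $a=r$. By \eqref{high} we have $\K[E_{k_a}]m_{a-1}=\K[F_{k_a}]m_a$. So \eqref{EF} gives
$$
U^+_{p_{a-1}^{-1}}m_{a-1}=U^+_{p_a^{-1}}\K[F_{k_a}]m_a=\K[F_{k_a}]U^+_{p_a^{-1}}m_a=U^-_{p_{a-1}}m .
$$

By Theorem \ref{known}(c), $\Psi(f)=0$ if and only if $T_p\iota(f)$ vanishes on $U^+_{z^{-1}}=U^+_wU^+_{p^{-1}}$. By the case $a=0$, this happens if and only if $\iota(f)$ vanishes on $U^+_wU^-_p=U^+_wU^-_uU^-_s$. The monomials in this space that involve some $F_{i'}$ have degrees outside $Q$, so $\iota(f)$ vanishes on them in any case. The condition is thus $f(U^+_wU^-_u)=0$.
\end{proof}

\begin{lemma}\label{im}
For each $g\in\bB(\wt\cN)\cap\cN(z)$ there are a monomial $\tau^a$ in the $\tau_i$ and an element $b\in\bB\cap\wh\cO^+$ with $\tau^ag\doteq\Phi(b)$.
\end{lemma}

\begin{proof}
We first specialize to $q^{1/2}=1$ over $\C$. Then $\wt\cN$ becomes the coordinate ring of the pro-unipotent group $\wt N$, and $\Phi$ becomes an algebra homomorphism $\Phi_1$. Let $\Theta$ be its image with the $\tau_i$ inverted. We show that $\Theta$ contains the specialization of $\cN(z)$.

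Choose the standard Weyl group representatives for which $T_pm=\ol pm$. Each $n\in\wt N$ factors uniquely as
$$
n=n_1\cdot\ol un_2\ol u^{\,-1}\cdot\ol pn_3\ol p^{\,-1},
$$
where $n_1\in N(u):=\wt N\cap u\wt N^-u^{-1}$, $n_2=\prod_i\exp(a_iE_{i'})$ and $n_3\in\wt N\cap p^{-1}\wt Np$, see \cite[\S6.1]{Ku}. The element $n_3$ preserves the top of $\wt V(\la)$. The element $n_1\ol u$ lies in the Levi subgroup of $I$, so it commutes with the projection to the top. For $m$ of weight $\nu$ in the top, the top component of $n_2\ol sm$ is $\prod_ia_i^{\langle h_{i'},\nu\rangle}m$. Denote this diagonal operator by $\mathsf a$. Then
\begin{equation}\label{fact}
\Phi_1(c_{\xi,m})(n)=\xi(n\ol pm)=\xi(n_1\ol u\,\mathsf a\,n_3m).
\end{equation}

Taking $c_{\xi,m}=t_i$ shows that $\tau_i=a_i$. Next take $m=v_\la$ with $\la\in\sum_{i\in I}\Z_{\ge0}\vpi_i$. This gives the functions $\xi(n_1v_{u\la})$. They span $\C[N(u)]$, because $a\mapsto av_{u\la}$ is injective on any given finite dimensional subspace of $U(\mathrm{Lie}\,N(u))$ when $\la$ is large. So $\Theta$ contains all regular functions of $n_1$ and the $a_i^{\pm1}$.

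The group $N(u)$ acts locally finitely on the restricted dual of the top. We can therefore cancel $n_1\ol u\,\mathsf a$ in \eqref{fact}, and conclude that $\Theta$ contains the matrix entries of $n_3$ on all tops.

Each generator $\theta_k$ of $\cN(z)$ specializes to a function $\xi(nv_{z'\vpi_j})$, where $z'$ is an initial subword of a reduced word for $z$. We choose the word to begin with words for $u$ and $s$. If $z'$ is an initial subword of $p$, then $\ol pn_3\ol p^{\,-1}$ fixes $v_{z'\vpi_j}$, and the function is a polynomial in $n_1$ and the $a_i$. Otherwise $z'=py$ with $y\in W$, and
$$
nv_{z'\vpi_j}=n_1\ol un_2\ol s\,n_3v_{y\vpi_j}.
$$
Since $v_{y\vpi_j}$ lies in the top, the function again belongs to $\Theta$.

Now let $g$ be as in the lemma. For large $a$, the specialization of $\tau^ag$ equals $\Phi_1(f)$ for some $f$. Expand $f$ in the basis $\bB$. After increasing $a$, we may assume that all basis elements that occur lie in $\wh\cO^+$. By Theorem \ref{known}(c), $\tau^ag$ belongs to $\bB(\wt\cN)$ up to $\doteq$. The set $\bB(\wt\cN)$ remains linearly independent at $q^{1/2}=1$, so the lemma follows from \eqref{based}.
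\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{iso}}]
By Lemma \ref{ker}, $\wh\cO/\cI_{u,w}$ embeds in $\cC(z)^\natural$. By \eqref{frozen}, the frozen minors are regular and normal, and the embedding extends to $\wh R^{u,w}$. By \eqref{based} and Theorem \ref{known}(c), it maps $\bB^{u,w}$ into the set of elements $q^*g[\nu]$ with $g\in\bB(z)$.

Conversely, let $g\in\bB(z)$. By Lemma \ref{im} and \eqref{frozen}, some $q^*g[\nu]$ is the image of an element of $\bB^{u,w}$. Multiplying by Laurent monomials in the $\De_{u\vpi_i,\vpi_i}$ gives all other $\nu$ allowed by \eqref{cons}. This proves (b) and the surjectivity of $\Psi$.
\end{proof}

\section{Quantum cluster algebra structures on $R_q[G^{u,w}]$}\label{clust}

In this section we prove parts (1) and (2) of the Main Theorem, first for the framed datum and then in general. Throughout, $\kk$ is an integral domain with a unit $q^{1/2}$. The case $\kk=\A$ is included.

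\subsection{Unipotent cells over an integral domain}

\begin{lemma}\label{base}
Let $z$ be any Weyl group element and $\Sigma$ a seed of $\cN(z)$. Then $\cC(z)\otimes_\A\kk$ embeds in $T(\Sigma)_\kk$, with image $\cA(\Sigma)_\kk=\cU(\Sigma)_\kk$.
\end{lemma}

\begin{proof}
We may take the seed of the chain $([1,m])_m$. By Theorem \ref{known}(b), the ordered monomials in the $\theta_k$ have distinct lexicographically leading terms, with unit coefficients. So $\cN(z)_\kk:=\cN(z)\otimes\kk$ embeds in $T(\Sigma)_\kk$. The exchange relations show that cluster variables specialize to cluster variables. Hence $\cN(z)_\kk=\ol\cA(\Sigma)_\kk$.

Let $\mathcal V(z)$ be the set of $f\in T(\Sigma)_\kk$ that involve only nonnegative powers of the frozen variables and that lie in the tori of all seeds adjacent to $\Sigma$. It contains $\cN(z)_\kk$. Every element of $\cU(\Sigma)_\kk$ lies in $\mathcal V(z)$ after multiplication by a frozen monomial. So it suffices to show that $\mathcal V(z)\subseteq\cN(z)_\kk$.

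We use induction on $n=\ell(z)$, the case $n=0$ being trivial. For fixed $n$ we use induction on the degree $c$ of
$$
f=f_0+f_1D_n+\dots+f_cD_n^c\in\mathcal V(z),
$$
where the $f_j$ are Laurent polynomials in $D_1,\dots,D_{n-1}$. Let $n'$ be the previous occurrence of the letter $j_n$, with $D_{n'}:=1$ if there is none. We claim that $f_cD_{n'}^c\in\mathcal V(z_{n-1})$.

The exchange relations at the indices other than $n'$ do not involve $D_n$. So each $f_j$ lies in the adjacent tori for $z_{n-1}$, and it remains to bound the negative powers of $D_{n'}$. Expand $f$ in the seed obtained by mutation at $n'$. This shows that for $a>0$ the coefficient of $D_{n'}^{-a}$ in $f$ is a multiple of a product of $a$ binomials. The two terms of each binomial have degrees $0$ and $1$ in $D_n$. If the coefficient is nonzero, its highest and lowest degrees in $D_n$ differ by at least $a$, since $\kk$ is a domain. Hence $a\le c$, which proves the claim.

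By induction, $f_cD_{n'}^c\in\cN(z_{n-1})_\kk$. By Theorem \ref{known}(b), for a suitable power of $q^{1/2}$ the element $f-q^*f_cD_{n'}^c\theta_n^c$ of $\mathcal V(z)$ has degree less than $c$ in $D_n$. This completes the induction.
\end{proof}

\subsection{The framed datum}\label{match}
Fix a double reduced word $\bi$. Write $z$ as the word formed by the negative letters of $\bi$, then the letters $i'$, then the positive letters of $\bi$ in reverse order. The elements $x_k$ and $py_k$ are initial subwords of this word. Let $\mathsf I_k$ be the interval of positions $[\ell(x_k)+1,\ell(py_k)]$. Then $\mathsf I_L$ is the block of primed letters, and $\mathsf I_{k-1}$ is obtained from $\mathsf I_k$ by adding one position, with letter $|i_k|$.

Consider the chain that first fills up $\mathsf I_L$ and then passes through $\mathsf I_{L-1},\dots,\mathsf I_0$. Let $\wt\Sigma$ be its seed. Its variables are the normalizations of $\tau_i=\Phi(X_{i'})$ and of
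$$
D(x_{k-1}\vpi_{|i_k|},py_{k-1}\vpi_{|i_k|})=\Phi(X_{k^-}),\qquad k=L,\dots,1.
$$
We denote them by $\wt X_{i'}$ and $\wt X_{k^-}$. With this labeling, the indices of $\wt\Sigma$ are those of $\Sigma_\bi$ except for the indices of the variables $\De_{u\vpi_i,\vpi_i}$, $i\in I$. The two seeds have the same exchangeable indices. Let $\pi$ be the projection of exponent vectors that deletes the $|I|$ exceptional coordinates.

Extend $\flat$ to an anti-involution of $T(\wt\Sigma)^\natural$ by $(g[\nu])^\flat:=q^{(p\nu,\deg g)}g^\flat[\nu]$. If $g^\flat=g$, then
$$
g\langle\nu\rangle:=q^{(p\nu,\deg g)/2}g[\nu]
$$
is fixed by $\flat$. The minor $D(x\la,py\la)$ has degree $\be=x\la-py\la$, and $2(py\la,\be)=-(\be,\be)$. So Theorem \ref{iso}(a) shows that
\begin{equation}\label{flat}
\Psi(\De_{x\la,y\la})\ \text{is fixed by $\flat$ for all $x,y\in W$.}
\end{equation}
Let $\nu(g)$ be the second component of the biweight of $X^g$. We obtain
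\begin{equation}\label{mon}
\Psi(X^g)=\wt X^{\pi g}\langle\nu(g)\rangle,
\end{equation}
because the two sides agree up to $\doteq$ and both are fixed by $\flat$.

The map $\nu$ sends $\ker\pi$ isomorphically onto $\bigoplus_{i\in I}\Z\vpi_i$. Hence the right hand sides of \eqref{mon} form a basis of $T(\wt\Sigma)^\natural$. Thus the variables of $\Sigma_\bi$ generate a quantum torus that contains $\wh R^{u,w}$, and $\Psi$ identifies it with $T(\wt\Sigma)^\natural$.

By Lemma \ref{compat}, $\Psi(X^{b_k})=\wt X^{\pi b_k}[0]$ and $\deg\wt X^{\pi b_k}=0$. So $\wt X^{\pi b_k}$ quasicommutes with $\wt X_l$ exactly as $X^{b_k}$ does with $X_l$. The uniqueness in Theorem \ref{known}(a) gives $\pi b_k=\varepsilon\wt b_k$ for all $k$. After negating the $\wt b_k$ if necessary, the exchange matrix of $\wt\Sigma$ is obtained from that of $\Sigma_\bi$ by deleting frozen rows.

The projection $\pi$ commutes with $[\,\cdot\,]_+$ and with matrix mutation, and the two terms of \eqref{mut} have the same biweight. By induction, \eqref{mon} holds for every pair of seeds $\Sigma'$, $\wt\Sigma'$ obtained from $\Sigma_\bi$, $\wt\Sigma$ by the same sequence of mutations. In particular $\Psi(T(\Sigma'))=T(\wt\Sigma')^\natural$, and these identifications remain valid over $\kk$. Therefore
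$$
\Psi(\cA(\Sigma_\bi)_\kk)=\cA(\wt\Sigma)_\kk^\natural,\qquad
\Psi(\cU(\Sigma_\bi)_\kk)=\cU(\wt\Sigma)_\kk^\natural .
$$
By Lemma \ref{base} and Theorem \ref{iso}, both algebras equal $\Psi(\wh R^{u,w}\otimes\kk)$. By \eqref{mon}, Theorem \ref{known}(d) and Theorem \ref{iso}(b), all cluster monomials lie in $\bB^{u,w}$ up to $\doteq$.

\subsection{Change of the double word}
Let $\bi'$ be a second double reduced word for $(u,w)$. We use the following classical results for the double Bruhat cell $\wt G^{u,w}$ of the Kac--Moody group of $\wt C$. The minors of each double reduced word are algebraically independent on it \cite{W}. The seeds of $\bi$ and $\bi'$ are related by a sequence of mutations \cite{SW}.

At $q^{1/2}=1$ the ideal $\cI_{u,w}$ vanishes on $\wt G^{u,w}$, since products of one-parameter subgroups along $\bi$ with the torus are dense in the cell. So $\wh R^{u,w}\otimes\C$ maps to $\C[\wt G^{u,w}]$. This map is injective, because the source consists of Laurent polynomials in the minors of $\bi$.

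Apply the classical sequence of mutations to the quantum seed $\Sigma_\bi$. The resulting exchange matrix is that of $\Sigma_{\bi'}$. Each resulting variable $X$ has the same specialization as the corresponding minor $\De$ of $\Sigma_{\bi'}$. By \S\ref{match}, both $X$ and $\De$ lie in $\bB^{u,w}$ up to $\doteq$, and hence $X\doteq\De$. By \eqref{flat}, both $\Psi(X)$ and $\Psi(\De)$ are fixed by $\flat$. So $X=\De$. This proves (1) and (2) for the framed datum.

\subsection{Removing the framing}
Suppose first that $I=J$, so $C$ is invertible. The projection $\wt P\to P$ that kills the $\vpi_{i'}$ induces a surjection $\wh\cO\to\cO$ with $t_i\mapsto1$. It maps each coset of $Q$ in $\wt P$ bijectively onto a coset of $Q$ in $P$. Hence $\wh\cO\to\cO$ is bijective on each homogeneous component. It matches the minors and the ideals $\cI_{u,w}$, and by (B1) it matches the dual canonical bases. So the frozen minors are regular and normal in $\cO/\cI_{u,w}$, and $\wh R^{u,w}\to R^{u,w}$ is bijective on homogeneous components.

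The seed $\Sigma_\bi$ for $P$ is obtained from the framed one by setting the central frozen variables $t_i$ equal to $1$ and deleting their rows. This operation commutes with mutation. The biweights of the $t_i$ are linearly independent, so it is bijective on the homogeneous components of the quantum tori of all seeds. It therefore extends to the rings of fractions with homogeneous denominators, and is bijective on their components too. All the algebras and bases in (1) and (2) are homogeneous, so the statements descend. The argument is the same over $\kk$.

Finally let $I\subseteq J$ be arbitrary and $u,w\in W_I$. Restriction to $U_I$ embeds $\cO_J/\cI_{u,w}$ in $\cO_I/\cI_{u,w}$. By Lemma \ref{iota}, the image contains the image of $\cO_I^+$. So the embedding becomes an isomorphism after inverting the frozen minors $t_j$, $j\in J\setminus I$. It matches the seeds. By the same lemma, the spanning set $\bB^{u,w}$ for $I$ is contained in the one for $J$, and so the two agree up to $\doteq$. This completes the proof of (1) and (2). \qed

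\section{The quantum cluster algebra structure on $R_q[G]$}\label{group}

In this section we prove part (3) of the Main Theorem. We assume that $\g$ is finite dimensional and simple and that $I=J$. We set $N:=\ell(w_0)$ and $\rho:=\sum_i\vpi_i$.

\subsection{Statement of the results}
Here $\cI_{w_0,w_0}=0$. By part (1), the algebra $\ol\cA:=\ol\cA(\Sigma_\bi)$ does not depend on the double reduced word $\bi$ for $(w_0,w_0)$. By \cite[Theorem A]{OQY}, $\cO=\ol\cU(\Sigma_\bi)$, so $\ol\cA\subseteq\cO$. We have to prove the opposite inclusion.

For $\la\in P^+$ let $R^+_\la$ and $R^-_\la$ consist of the elements of $\cO$ of the form $c_{\xi,v_\la}$ and $c_{\xi,v_{w_0\la}}$, respectively. The subalgebras $R^\pm=\bigoplus_\la R^\pm_\la$ generate $\cO$ \cite[Proposition 3.3]{L2}. The algebra $R^+$ is the common kernel of the $E_i$ in $\cO$. The map
$$
\kappa:R^+\to R^-,\qquad c_{\xi,v_\la}\mapsto c_{\xi,v_{w_0\la}},
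$$
is an algebra isomorphism, because $v_{w_0\la}\otimes v_{w_0\mu}$ is the extremal vector $v_{w_0(\la+\mu)}$ of $V(\la+\mu)\subseteq V(\la)\otimes V(\mu)$.

By \eqref{bk}, the vector $b_k$ involves only the stages from $k-1$ to $k^+$. So the variables in an interval of stages $[a,b]$, together with the vectors $b_k$ for $a<k<k^+\le b$, form a quantum seed. We call it a \emph{subseed}. Its cluster variables are cluster variables of the whole seed.

Fix a reduced word $(i_1,\dots,i_N)$ for $w_0$. Take a double word that ends with $-i_1,\dots,-i_N$, and let $\Sigma^+$ be the subseed of this final block. We number its stages from $0$ to $N$. Its variables of stage $k$ are $\De_{x_k\vpi_j,\vpi_j}\in R^+$, where $x_k=s_{i_1}\cdots s_{i_k}$. Let $\cA^+\subseteq\ol\cA$ be generated by the cluster variables of the seeds $\Sigma^+$ for all reduced words.

If $f$ is such a cluster variable, then $fX^a\in R^+$ for some monomial $X^a\in R^+$. Hence $(E_if)X^a=0$ for all $i$, and $f\in R^+$. The map $\kappa$ sends $\Sigma^+$ to the subseed of the initial block of a double word that begins with $-i_1,\dots,-i_N$. Therefore
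\begin{equation}\label{plus}
\cA^+\subseteq R^+,\qquad \kappa(\cA^+)\subseteq\ol\cA .
\end{equation}
Set $\delta_x:=\De_{x\rho,\rho}\in\cA^+$ for $x\in W$. The two steps of the proof are the following.

\begin{proposition}\label{local}
For all $x\in W$ and $f\in R^+$, the elements $\delta_x^nf$ and $f\delta_x^n$ belong to $\cA^+$ for all large $n$.
\end{proposition}

\begin{proposition}\label{global}
For each $\la\in P^+$, the spaces $R^+_\la R^+_{n\rho}$ and $R^+_{n\rho}R^+_\la$ are contained in $\cA^+$ for all large $n$.
\end{proposition}

\subsection{Proof of Proposition \ref{local}}
Classically, the translate by $x$ of the big cell of the flag variety is the product of a Schubert cell and an opposite Schubert cell. We find cluster coordinates on the two factors and then compare ranks.

Choose the reduced word for $w_0$ so that $x=x_\ell$, where $\ell=\ell(x)$. The algebra $R^+$ embeds in $\cO/\cI_{w_0,1}$. By part (1) for the pair $(w_0,1)$, every element of $R^+$ becomes a polynomial in the variables of $\Sigma^+$ after multiplication by a monomial in them. Thus
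\begin{equation}\label{inT}
R^+\subseteq T(\Sigma^+).
\end{equation}
The variables of $\Sigma^+$ are
$$
Z_j:=\De_{x\vpi_j,\vpi_j},\qquad V_k:=X_{k^-}\quad(k\le\ell),\qquad V_k:=X_k\quad(k>\ell).
$$
Let $\Sigma_1$ and $\Sigma_2$ be the subseeds of the stages $[0,\ell]$ and $[\ell,N]$. The $Z_j$ are frozen in both, so they quasicommute with the cluster variables of both.

\begin{lemma}\label{Y}
There are elements $Y_1,\dots,Y_N\in T(\Sigma^+)$ with the following properties. Each of them is, up to $\doteq$, the product of a cluster variable of $\Sigma_1$ or $\Sigma_2$ and a Laurent monomial in the $Z_j$. Moreover,
\begin{align*}
Y_k&=X^{e_{k^-}-e_k}+(\text{a Laurent polynomial in the stages }[k,\ell]),&&k\le\ell,\\
Y_k&=X^{e_k-e_{k^-}}+(\text{a Laurent polynomial in the stages }[\ell,k-1]),&&k>\ell.
\end{align*}
\end{lemma}

\begin{proof}
The seed $\Sigma_1$ is isomorphic to the seed of the word $(-i_1,\dots,-i_\ell)$ for the pair $(x,1)$. The chain of \S\ref{match} for this word adds the primed positions and then the positions $\ell,\dots,1$. The variable added with position $k$ is $\wt X_{k^-}$. By Theorem \ref{known}(b), the cluster variable $\theta_k$ equals $q^*\wt X^{\pi(e_{k^-}-e_k)}$ plus a Laurent polynomial in the $\wt X_{i'}$ and the $\wt X_{l^-}$ with $l>k$.

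Take the corresponding cluster variable under \eqref{mon} and set all $t_i$ equal to $1$. The kernel of $\pi$ corresponds to the Laurent monomials in the $Z_j$. Multiplying by such a monomial and a power of $q^{1/2}$ gives $Y_k$ for $k\le\ell$.

Next consider the seed of the word $(-i_N,\dots,-i_{\ell+1})$ for the pair $(w_0x,1)$. Its stage $N-k$ has the Weyl group element $w_0x_k$. Match this stage with stage $k$ of $\Sigma_2$. By \eqref{comm} and \eqref{bk}, the matching negates both $\Lambda$ and the exchange matrix. It thus defines an $\A$-linear antiisomorphism of quantum tori that preserves cluster variables. The case $k>\ell$ now follows from the first case.
\end{proof}

Order the Laurent monomials lexicographically, comparing first the exponents of $V_1,\dots,V_\ell$, then those of $V_N,\dots,V_{\ell+1}$, and then those of the $Z_j$. The monomials displayed in Lemma \ref{Y} are the leading terms of the $Y_k$, and their exponents in the $V_k$ form a unitriangular matrix. So the products $Y^c=Y_1^{c_1}\cdots Y_N^{c_N}$, $c\in\Z_{\ge0}^N$, have distinct leading monomials with unit coefficients.

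Put $\be_k=x_{k-1}\al_{i_k}$. The element $Y_k$ has biweight $(\be_k,0)$ for $k\le\ell$ and $(-\be_k,0)$ for $k>\ell$. The first components of these biweights are exactly the images under $x$ of the negative roots. Hence the number of $Y^c$ of biweight $(\gamma,0)$ is $\mathfrak p(-x^{-1}\gamma)$, where $\mathfrak p$ is Kostant's partition function.

We may assume that $f\in R^+_\la$ has biweight $(x\la+\gamma,\la)$. Let $M$ be the homogeneous component of $R^+_{\la+n\rho}$ that contains $\delta_x^nf$ and $f\delta_x^n$. Then
$$
\operatorname{rank}M=\dim V(\la+n\rho)_{\la+n\rho+x^{-1}\gamma}\le\mathfrak p(-x^{-1}\gamma).
$$
Let $M'$ be the $\A$-span of the finitely many elements $\De_{x(\la+n\rho),\la+n\rho}Y^c$ with $Y^c$ of biweight $(\gamma,0)$. The minor is a monomial in the $Z_j$. For large $n$ it clears all denominators in Lemma \ref{Y}, so $M'\subseteq\cA^+$. By \eqref{plus}, $M'\subseteq M$, and the two modules have the same rank.

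The spanning elements of $M'$ have distinct leading monomials with unit coefficients. So $T(\Sigma^+)/M'$ is torsion free over $\A$. By \eqref{inT}, $M=M'\subseteq\cA^+$. \qed

\subsection{Proof of Proposition \ref{global}}
We need the following consequence of standard monomial theory.

\begin{lemma}\label{smt}
The $\A$-module $R^+_{n\rho}$ is spanned by products of $n$ elements of $R^+_\rho$, each of which consists of at most $N+1$ powers of elements $\delta_x$ and at most $N$ further factors.
\end{lemma}

\begin{proof}
Let $\{f_b\}_{b\in B(\rho)}$ be the basis of $R^+_\rho$ dual to the canonical basis of $V(\rho)$. The canonical basis of $V(\rho)^{\otimes n}$ is unitriangular over $\A$ with respect to the pure tensors. It contains the canonical basis of the submodule $V(n\rho)$, which is indexed by the highest connected component $B(n\rho)$ of the crystal $B(\rho)^{\otimes n}$ \cite[Chapter 27]{L1}. Hence the products $f_{b_1}\cdots f_{b_n}$ for the tuples in this component pair unitriangularly with the canonical basis of $V(n\rho)$. They therefore form a basis of $R^+_{n\rho}$.

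Realize the crystals by Lakshmibai--Seshadri paths \cite{Lit,Ka4}. A tuple lies in $B(n\rho)$ exactly when the concatenation of its paths is a Lakshmibai--Seshadri path of shape $n\rho$. The directions of such a path form a strictly monotone chain in the Bruhat order, so it has at most $N+1$ straight segments. Thus at most $N$ of the paths $b_j$ are not straight. The others fall into at most $N+1$ runs of equal straight paths. For the straight path $b$ to $x\rho$ we have $f_b=\delta_x$.
\end{proof}

Fix $\la$. The modules $R^+_\mu$ are finitely generated. By Proposition \ref{local}, for each $d$ there is an integer $M(d)$ such that
\begin{equation}\label{absorb}
\delta_x^mg,\ g\delta_x^m\in\cA^+
\end{equation}
for all $m\ge M(d)$, all $x\in W$, and all $g\in R^+_{j\rho}+R^+_{\la+j\rho}$ with $j\le d$. Choose integers $1=m_0<m_1<\dots<m_{N+2}$ with
$$
m_{j+1}\ge2M\big((N+1)m_j+N\big),
$$
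and let $n>(N+1)m_{N+2}+N$.

Consider a product as in Lemma \ref{smt}, multiplied on the left or on the right by an element of $R^+_\la$. It contains at most $N+1$ powers $\delta_x^m$. So one of the $N+2$ intervals $[m_j,m_{j+1})$ contains none of their exponents. Call a power \emph{long} if its exponent is at least $m_{j+1}$. By the choice of $n$ there is a long power.

The long powers cut the rest of the product into blocks. Each block is adjacent to a long power. It has at most $(N+1)m_j+N$ factors from $R^+_\rho$, and possibly the factor from $R^+_\la$. Split each long power into two powers with exponents at least $M((N+1)m_j+N)$, and attach one of them to each of its two neighboring blocks. By \eqref{absorb}, this writes the product as a product of elements of $\cA^+$. \qed

\subsection{Proof of part (3) of the Main Theorem}
Let $\{m_j\}$ be the canonical basis of $V(n\rho)$ and $\{\xi_j\}$ the dual basis. The antipode axiom for $\De_{n\rho,n\rho}$ reads
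$$
\sum_jc^-_jc^+_j=1,\qquad c_j^-:=S(c_{\xi_{n\rho},m_j}),\quad c_j^+:=c_{\xi_j,v_{n\rho}}\in R^+_{n\rho}.
$$
The element $c_j^-\in\cO$ is a matrix coefficient of $V(n\rho)^*\cong V(n\rho)$ at its lowest weight vector $\xi_{n\rho}$. So $c^-_j\in R^-_{n\rho}$.

Fix $\la\in P^+$. By Proposition \ref{global} and \eqref{plus}, for large $n$ the spaces $R^\pm_{n\rho}$, $R^+_{n\rho}R^+_\la$ and $R^-_\la R^-_{n\rho}$ lie in $\ol\cA$. For $f\in R^+_\la$ and $f'\in R^-_\la$ we get
$$
f=\sum_jc^-_j\,(c^+_jf)\in\ol\cA,\qquad f'=\sum_j(f'c^-_j)\,c^+_j\in\ol\cA .
$$
Since $R^+$ and $R^-$ generate $\cO$, we conclude that $\cO=\ol\cA$. \qed

\medskip
By part (2), $\bB$ is a part of a basis of $R^{w_0,w_0}$ that contains all cluster monomials. This has two consequences. First, the cluster monomials without frozen denominators lie in $\bB$ up to $\doteq$, which recovers a result of \cite{FL}. Second, $\cO\otimes\kk$ embeds in $R^{w_0,w_0}\otimes\kk$. So parts (1) and (3) give $R_q[G]_\A\otimes_\A\kk=\ol\cA(\Sigma_\bi)_\kk$ for every integral domain $\kk$ and every $q^{1/2}\in\kk^*$.

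\end{document}
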